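\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Furstenberg sets in medium and high dimension]{An improved bound
for the Hausdorff dimension of Furstenberg sets in medium and high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $s$-Furstenberg set in $\R^n$ meets a line in every direction in a set
of Hausdorff dimension at least $s$. Its dimension is at least
$\frac{n-1}{2}+s$, and is conjectured to exceed this elementary bound by at
least $(n-1)s/2$. We prove that for $s\le 1/2$ the excess is at least
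$(n-71)s/105$, which is the conjectured order of magnitude in both $n$ and
$s$. For every $n\ge4$ and all sufficiently small $s$ we prove the lower
bound $s+\frac{n-1}{2-s}$, which gives more than half of the conjectured
excess. No stickiness or regularity is assumed. The proofs combine the planar
theorem of Ren and Wang with an analysis of plany configurations.
\end{abstract}

\maketitle

\section{Introduction}

We study the following generalization of Besicovitch sets.

\begin{definition}
Let $0<s\le1$. A set $E\subset\R^n$ is an \emph{$s$-Furstenberg set} if for
every direction there is a line $\ell$ in that direction with
$\dimH(E\cap\ell)\ge s$.
\end{definition}

Besicovitch sets are examples with $s=1$. Wolff \cite{W1} showed that they
have dimension at least $(n+2)/2$. Bourgain \cite{B} and Katz and Tao
\cite{KT} raised the coefficient of $n$ above $1/2$. In low and medium
dimension, Katz, {\L}aba and Tao \cite{KLT} and {\L}aba and Tao \cite{LT}
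passed Wolff's bound for the Minkowski dimension by studying sticky, plany
and grainy sets. The Kakeya conjecture has since been proved in $\R^3$ by
Wang and Zahl \cite{WZ}, and a manuscript of OpenAI \cite{OAI} on local
smoothing gives it, together with the Kakeya maximal estimate, in every
dimension.

The case $s<1$, popularized by Wolff \cite{W2}, is not settled by these
results. Lattice examples lead to the \emph{Furstenberg set conjecture}
\begin{equation}\label{conj}
\dimH E\ \ge\ \frac{n-1}{2}+\frac{n+1}{2}\,s ;
\end{equation}
see \cite{Z}, \cite{WW}. Ren and Wang \cite{RW} proved it in the plane,
building on work of Orponen and Shmerkin \cite{OS}. In $\R^n$, the fact that
two points determine a line and the Kakeya maximal estimate give,
respectively, the two bounds in
\begin{equation}\label{known}
\dimH E\ \ge\ \max\Big(\frac{n-1}{2}+s,\ ns\Big).
\end{equation}
For $s\le1/2$ this is $n/2+O(1)$, and we know of no earlier result that
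raises the coefficient of $n$ in this range. There is a reason for the
barrier. After a generic projective change of variables,
$\R^n\subset\mathbf{C}^n$ meets a complex line in almost every direction in
half of its dimension. Thus arguments which also work over $\mathbf{C}$
cannot pass $n/2$ at $s=1/2$.

Our first result passes this barrier by an amount linear in $n$.

\begin{theorem}\label{high}
Let $n\ge4$ and $0<s\le1/2$. Every $s$-Furstenberg set $E\subset\R^n$ obeys
$$\dimH E\ \ge\ \frac{n-1}{2}+s+\frac{n-71}{105}\,s .$$
\end{theorem}

In view of the examples behind \eqref{conj}, this determines the least
possible value of $\dimH E-\frac{n-1}{2}-s$ up to an absolute constant
factor, for all $n\ge 72$ and $s\le1/2$. Our second result covers the medium
dimensions as well.

\begin{theorem}\label{medium}
For every $n\ge4$ there is $s_0(n)>0$ such that, if $0<s\le s_0(n)$, every
$s$-Furstenberg set $E\subset\R^n$ obeys
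$$\dimH E\ \ge\ s+\frac{n-1}{2-s}.$$
\end{theorem}

Both theorems fall short of \eqref{conj}, which we do not prove. The
constants have not been optimized, and our $s_0(n)$ is extremely small. The
only deep result that we use is the planar theorem of \cite{RW}. In
particular we do not use \cite{WZ} or \cite{OAI}.

Several ideas are borrowed. The division into broad and plany configurations,
and the use of planiness to reach a contradiction, go back to \cite{KLT},
\cite{LT}. Passing to convex sets that contain many tubes is central to
\cite{WZ}. Summing entropy gains over short ranges of scales is the method of
Hochman and Shmerkin \cite{HS}, and conditionally independent copies are the
entropy form of the counting in \cite{KT}. Furstenberg problems for
spread-out configurations have been studied by Cohen, Shmerkin, Wang and
Zakharov \cite{CSWZ}. Our Proposition \ref{broad} is of that general type and
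may overlap with their results, which we do not use.

Here is the plan. In Sections \ref{notation} and \ref{discrete} we recast the
problem in terms of a random line and a random point on it. Section
\ref{planar} contains the planar input. In Section \ref{broad-sec} we treat
the case where the lines through a point span many directions at a coarse
scale. We apply the planar estimate to each coordinate in each short range of
scales, and the gains add up. In Section \ref{cell-sec} we attach a number to
each configuration, which is negative for a counterexample and bounded below,
and show that a counterexample is plany. Sections \ref{high-sec} and
\ref{medium-sec} show in two different ways that the number attached to a
plany counterexample can be lowered by a fixed amount. This gives the two
theorems.

\section{Notation and preliminaries}\label{notation}

We put $d=n-1$ and write points of $\R^n$ as $(t,X)\in\R\times\R^d$. The pair
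$(x,v)\in\R^d\times\R^d$ stands for the line $t\mapsto(t,x+tv)$,
$0\le t\le1$. The scale $\delta$ tends to zero along a sequence, and we pass
to subsequences freely. We write $A\lessapprox B$ for
$A\le\delta^{-o(1)}B$, and \emph{within $\delta^p$} means at distance
$\lessapprox\delta^p$. Constants in $O(\cdot)$ may depend on $n$ and $s$.

For a vector $y$ and $u\ge0$, we let $y_u$ be the dyadic cube of side
comparable to $\delta^u$ that contains $y$, or its centre. We call this $y$
\emph{at depth $u$}. Coordinates are written as superscripts, so that
$y^{>k}=(y^{k+1},\dots,y^d)$.

A \emph{variable} is a random variable, depending on $\delta$, whose number of
values is at most a fixed power of $1/\delta$. A countable family of variables
is \emph{uniform} if each finite tuple $a$ from it has a number $H(a)$ such
that every value of $a$ has probability $\delta^{H(a)+o(1)}$.

Every countable family becomes uniform on an event of probability
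$\delta^{o(1)}$. Indeed, given $N$ tuples, pigeonholing gives an event of
probability $p\gtrapprox1$ on which the values of each tuple have comparable
original probabilities. We then repeatedly delete any value that retains less
than a fraction $p/2N$ of its probability, which removes mass at most $p/2$.
Finally we let $N\to\infty$ slowly. Passing to an event of probability
$\delta^{o(1)}$ and restoring uniformity is called a \emph{refinement}. A
tuple that was already uniform keeps its value of $H$, since its range can
only shrink and its probabilities grow by factors $\lessapprox1$.

We refine tacitly whenever new variables are introduced. We also arrange that
each distance we examine is $\delta^{\gamma+o(1)}$ for a fixed
$\gamma\in[0,\infty]$. Since $H$ is Lipschitz in the depth, it suffices to
include the rational depths and those that occur explicitly.

The number $H(a)$ is the limit of the Shannon entropy of $a$ divided by
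$\log(1/\delta)$. We define $H(a\mid b)$ and $I(a;b\mid c)$ as usual, and the
Shannon inequalities hold. We say that $a$ is \emph{determined} by $b$ if
$H(a\mid b)=0$; this is so if $b$ leaves $\lessapprox1$ choices for $a$. We
say that $a,b$ are \emph{independent given $c$} if $I(a;b\mid c)=0$. In that
case
\begin{equation}\label{markov}
I(a;b)=I(a;c)-I(a;c\mid b),\qquad\text{and so}\qquad I(a;c\mid b)\le I(a;c).
\end{equation}

We use two operations. \emph{Fixing} $b$ means conditioning on any one value
of $b$, and it replaces $H(\cdot)$ by $H(\cdot\mid b)$. A \emph{copy of $a$
over $b$} is a new variable $a'$, sampled from the law of $a$ given $b$,
conditionally independently of all earlier variables. It is independent of
those variables given $b$. The pair $(a',b)$ obeys all the geometric
relations and has all the entropies of $(a,b)$.

Finally, suppose that $H(t_u\mid c)>0$ for all $u>0$, and that $t'$ is a
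function of $c$. Then
\begin{equation}\label{sep}
|t-t'|\gtrapprox1,
\end{equation}
because otherwise $c$ would determine $t_u$ for some $u>0$.

\section{The discrete problem}\label{discrete}

\begin{definition}
A \emph{configuration} consists of a line $W=(x,v)$ and a time
$t\in\delta\Z\cap[0,1]$, both variables. We require that the values of $W$
lie in a bounded set and have $\delta$-separated directions $v$, and that
\begin{equation}\label{frost}
H(t_u\mid W)\ge su\qquad(0\le u\le1).
\end{equation}
Its \emph{point} is $Z=(t,(x+tv)_1)$, and its \emph{multiplicity} is
$m=H(W\mid Z)$.
\end{definition}

\begin{lemma}\label{two}
If $Y$ is a function of $W$, then $H(W\mid Y)\ge2H(W\mid Y,Z)$.
\end{lemma}

\begin{proof}
Let $Z'$ be a copy of $Z$ over $W$. By \eqref{frost} and \eqref{sep}, the pair
$(Z,Z')$ determines $W$. Hence by \eqref{markov}
$$H(W\mid Y,Z)=I(Z';W\mid Y,Z)\le I(Z';W\mid Y)=H(W\mid Y)-H(W\mid Y,Z).
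\qedhere$$
\end{proof}

Thus $2m\le H(W)$, which is the elementary bound in \eqref{known}. We shall
improve it as follows.

\begin{proposition}\label{main}
Let $0<s<1$ and let $1\le r\le d$ be an integer. Assume one of the following.
\begin{itemize}
\item[(a)] There is $\kappa\in[s/2,1)$ with
\begin{equation}\label{star}
\frac{1-s+\kappa}{1-\kappa}\,\big(\kappa(2r-d)+1+s-3\kappa\big)+sr
<\kappa(d-r+1).
\end{equation}
\item[(b)] $r=d$ and $s\le s_0(n)$.
\end{itemize}
Then every configuration with $H(W)=d$ obeys $(2-s)m\le d-sr$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{high} and \ref{medium}]
Both bounds are continuous in $s$. We may therefore decrease $s$ slightly and
assume that $E$ meets its lines in sets of dimension greater than $s$. Let
$\alpha>\dimH E$.

After a translation in $t$, there is a set of directions $v\in[0,1]^d$ of
positive outer measure with the following property. The corresponding lines
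$(x,v)$ lie in a bounded set, and for each of them the set of $t\in[0,1]$
with $(t,x+tv)\in E$ has $s$-dimensional Hausdorff content bounded below.

Cover $E$ by arbitrarily small dyadic cubes $Q$ with
$\sum\operatorname{side}(Q)^\alpha\le1$. Pigeonholing twice with the weights
$k^{-2}$, we find $\delta=2^{-k}$ and a set of directions of outer measure
$\gtrsim k^{-2}$, for each of which the cubes of side $\delta$ capture content
$\gtrsim k^{-2}$. Choose $\delta^{-d+o(1)}$ of these lines with
$\delta$-separated directions, and let $W$ be uniformly distributed on them.
By the discrete Frostman lemma we can choose $t\in\delta\Z\cap[0,1]$, given
$W$, so that each interval $J$ of length at least $\delta$ has probability
$\lessapprox|J|^s$ and $(t,x+tv)$ is within $O(\delta)$ of one of these cubes.

After refinement this is a configuration with $H(W)=d$ and $H(Z)\le\alpha$.
Writing $e=2r-d$, we obtain from Proposition \ref{main}
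\begin{equation}\label{dim}
\alpha\ \ge\ H(Z\mid W)+H(W)-m\ \ge\ s+\frac d2+\frac{se}{2(2-s)} .
\end{equation}
In case (b) we have $e=d$, and this is Theorem \ref{medium}.

For Theorem \ref{high} take $\kappa=2/3$. Then \eqref{star} reads
$$(22-9s)e<(2-3s)d+4+6(1-s)(5-3s).$$
We may thus choose $r$ so that $e\ge\frac{2-3s}{22-9s}\,d-2$. The function
$\frac{2-3s}{2(2-s)(22-9s)}$ decreases on $[0,\frac12]$ to the value
$\frac1{105}$. So the last term of \eqref{dim} is at least
$\frac{sd}{105}-\frac{2s}{3}=\frac{(n-71)s}{105}$.
\end{proof}

\section{The planar estimate}\label{planar}

A $\delta$-separated set $A$ is a \emph{$(\delta,\sigma,C)$-set} if every ball
of radius $\rho\ge\delta$ contains at most $C\rho^\sigma\#A$ of its points. We
state the theorem of Ren and Wang with the roles of points and lines
exchanged.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{rw}
Let $0<\sigma\le1$, $0<w\le2$ and $\eps>0$. There is $\eta>0$ such that the
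following holds for small $\delta$. Let $\mathcal L\subset[0,1]^2$ be a
nonempty $(\delta,w,\delta^{-\eta})$-set. For each $(a,b)\in\mathcal L$ let
$T_{a,b}\subset[0,1]$ be a $(\delta,\sigma,\delta^{-\eta})$-set with between
$M$ and $2M$ elements. Then the points $(\tau,a+\tau b)$, $\tau\in T_{a,b}$,
meet at least $\delta^{\eps-\min(w,(w+\sigma)/2,1)}M$ squares of the
$\delta$-grid.
\end{theorem}

\begin{lemma}\label{local}
For every $\eps>0$ there is $\eps'>0$ with the following property. Let
$\ell=(a,b)$ and $p=(\tau,\xi)$ be bounded variables in $\R^2$, taken at depth
$1$, with $0\le\tau\le1$ and $|\xi-a-\tau b|\lessapprox\delta$. Suppose that
$\eps\le\beta\le1$ and $H(b_\rho\mid p)\ge\beta\rho-\eps'$ for
$0\le\rho\le1$. Then:
\begin{itemize}
\item[(i)] $I(\ell;p)\ge H(\tau\mid\ell)-\eps$.
\item[(ii)] If also $\eps\le\sigma\le1$ and
$H(\tau_\rho\mid\ell)\ge\sigma\rho-\eps'$ for $0\le\rho\le1$, then
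$I(\ell;p)\ge\min(1,\beta+\sigma)-\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $\ell'$ be a copy of $\ell$ over $p$, and write
$\max(|b-b'|,\delta)=\delta^{\gamma+o(1)}$. Then
$H(b_\gamma\mid p)=H(b_\gamma\mid p,\ell')=0$, so
$\gamma\le\eps'/\beta\le\eps$ if $\eps'\le\eps^2$. Two such lines locate $p$
up to entropy $\gamma$. By \eqref{markov},
$$I(\ell;p)\ge I(\ell;p\mid\ell')\ge H(p\mid\ell')-\gamma
=H(\tau\mid\ell)-\gamma .$$

For (ii), suppose that there are counterexamples with $\eps'\to0$. Taking a
sufficiently late term from each of their sequences produces a counterexample
with $\eps'=0$. So we may assume $\eps'=0$. Put
$$\omega=\inf_{0<\rho\le1}\rho^{-1}I(\ell_\rho;p_\rho).$$
For every $\rho$ we have
$H(\ell_\rho)=I(\ell_\rho;p_\rho)+H(\ell_\rho\mid p_\rho)
\ge(\omega+\beta)\rho$.
By uniformity, the values of $\ell_\rho$ form a
$(\delta^\rho,\omega+\beta,\delta^{-o(1)})$-set. The values of $\tau_\rho$
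accompanying any one of them form a $(\delta^\rho,\sigma,\delta^{-o(1)})$-set
of size $\delta^{-H(p_\rho\mid\ell_\rho)+o(1)}$. Applying Theorem \ref{rw} at
each scale $\delta^\rho$, we get
$$\omega\ge\min\Big(\omega+\beta,\ \frac{\omega+\beta+\sigma}{2},\ 1\Big).$$
Since $\beta>0$, this forces $\omega\ge\min(1,\beta+\sigma)$.
\end{proof}

\section{The broad case}\label{broad-sec}

We now treat configurations in which the lines through a point span $r$
independent horizontal directions at a coarse scale.

\begin{proposition}\label{broad}
Let $0<s<1$, $0<\lambda\le1$ and $\theta>0$. Let $Z$ be a variable, and let
$(t,X)\in[0,1]\times\R^d$ be a function of $Z$. Let
$L^{(k)}=(x^{(k)},v^{(k)})$, $0\le k\le r$, be bounded variables such that
$$|X-x^{(k)}-tv^{(k)}|\lessapprox\delta^\lambda,\qquad
H(t_u\mid L^{(k)})\ge su\quad(0\le u\le\lambda),$$
$$|(v^{(1)}-v^{(0)})\wedge\dots\wedge(v^{(r)}-v^{(0)})|
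\gtrapprox\delta^{r\theta}.$$
Then, writing $L=(x,v)$ for $L^{(0)}$, we have
$$I(L;Z)\ \ge\ (1-s)H(v_\lambda\mid Z)+sr\lambda-O(\sqrt\theta).$$
\end{proposition}

Informally, $I(L;Z)$ measures how unlikely it is that a random point lies on
a random line. We shall relax the incidence between the two, one coordinate
and one short range of depths at a time. Each relaxation lowers $I(L;Z)$ by
the mutual information of a planar configuration, which Lemma \ref{local}
bounds from below. Since mutual information is nonnegative, the sum of these
bounds is at most $I(L;Z)$.

Condition \eqref{frost} only controls $t$ on initial ranges of depths. For
this reason we restart the depth used for $t$ whenever we meet a new range in
which the directions through $Z$ have positive entropy.

\begin{proof}
We may assume that $\theta$ is small and that $\lambda/\sqrt\theta$ is large,
since otherwise the claim is trivial.

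\medskip\noindent\emph{Step 1. Coordinates.}
Let $a_k=v^{(k)}_{(r+2)\theta}$. These variables have total entropy
$O(\theta)$, so fixing them changes all entropies by $O(\theta)$. Let $M$ be
the matrix whose columns are $a_1-a_0,\dots,a_r-a_0$, followed by an
orthonormal basis of their orthogonal complement. Then $\|M\|\lessapprox1$
and $\|M^{-1}\|\lessapprox\delta^{-r\theta}$.

Apply the map $(t,X)\mapsto(t,M^{-1}(X-ta_0))$, and replace $\lambda$ by a
dyadic rational in $[\lambda-(r+1)\theta,\lambda-r\theta]$. This changes the
desired inequality by $O(\theta)$. The incidences still hold within
$\delta^\lambda$. With $e_k$ the standard basis vectors, we now have
\begin{equation}\label{frame}
|v|\lessapprox\delta^\theta,\qquad
|v^{(k)}-e_k|\lessapprox\delta^\theta\quad(1\le k\le r),
\end{equation}
and
$$g_k(u):=H(t_u\mid L^{(k)})\ge su-C\theta\qquad(0\le k\le r).$$

Let $0<\eta\le\theta$, $i+\eta\le\lambda$ and $1\le k\le r$. By \eqref{frame},
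the pair $(L^{(k)},t_i)$ determines $X_i$ and $X^{>k}_{i+\eta}$, while
$(L^{(k)},X^k_{i+\eta})$ determines $t_{i+\eta}$. Hence
\begin{equation}\label{top}
H(X^k_{i+\eta}\mid t_i,X_i,X^{>k}_{i+\eta})\ge g_k(i+\eta)-g_k(i).
\end{equation}
The left-hand side involves $Z$ alone.

\medskip\noindent\emph{Step 2. Windows.}
Put $s_1=s-\sqrt\theta$ and $g=g_0$. The Lipschitz function $g(u)-s_1u$
vanishes at $0$ and is at least $\sqrt\theta\,u-C\theta$. For each
$y\in(0,C\theta)$, consider the last $u\le\lambda$ at which it equals $y$.
These points are $O(\sqrt\theta)$, and they cannot form a null set. So we can
choose a point $0<u_1=O(\sqrt\theta)$ at which $g$ is differentiable and
\begin{equation}\label{clock}
g(u)-g(u_1)\ge s_1(u-u_1)\qquad(u_1\le u\le\lambda).
\end{equation}
In particular $g'(u_1)\ge s_1$. Let $0<\eps<s_1$, and let $\eps'$ be as in
Lemma \ref{local}. For all small $\eta$ we have
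\begin{equation}\label{first}
g(u_1-\eta+\rho)-g(u_1-\eta)\ge s_1\rho-\eps'\eta\qquad(0\le\rho\le\eta).
\end{equation}

Next we consider the directions. For $\eta=2^{-N}$, let $f_k^\eta$ be the
function on $[0,\lambda]$ that equals
$\eta^{-1}H(v^{\ge k}_{j+\eta}\mid Z,v_j)$ on each \emph{window}
$[j,j+\eta)$, $j\in\eta\Z$. Put $f^\eta_{d+1}=0$. By the chain rule, these
functions form a bounded supermartingale in $N$. They therefore converge in
$L^1$ to functions $f_k$, and for dyadic rationals $a<b$ we have
\begin{equation}\label{super}
H(v_b^{\ge k}\mid Z,v_a)\ge\int_a^bf_k,
\end{equation}
with equality when $k=1$. The functions $\beta_k=f_k-f_{k+1}$ take values in
$[0,1]$, and
$$\sum_k\int_0^\lambda\beta_k=H(v_\lambda\mid Z).$$
By \eqref{super} and continuity, for $0\le\rho\le\eta$,
$$H(v^k_{j+\rho},v^{>k}_{j+\eta}\mid Z,v_j)
\ge\int_j^{j+\rho}f_k+\int_{j+\rho}^{j+\eta}f_{k+1}.$$
Let $\beta_{k,j}$ be the mean of $\beta_k$ on the window $[j,j+\eta)$.
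Subtracting $H(v^{>k}_{j+\eta}\mid Z,v_j)$, we obtain
\begin{equation}\label{pencil}
H(v^k_{j+\rho}\mid Z,v_j,v^{>k}_{j+\eta})\ge\beta_{k,j}\rho-E_{k,j},
\end{equation}
where
$$E_{k,j}=\int_j^{j+\eta}\big(|f^\eta_{k+1}-f_{k+1}|
+|\beta_k-\beta_{k,j}|\big).$$
We have $\sum_jE_{k,j}\to0$ as $\eta\to0$. Call $j$ \emph{active for $k$} if
$\beta_{k,j}\ge\eps$ and $E_{k,j}\le\eps'\eta$. We now fix $\eta\le\min(\theta,u_1)$, so small that \eqref{first} holds
and
\begin{equation}\label{active}
\sum_{j\ \text{active for }k}\eta\beta_{k,j}\ \ge\ \int_0^\lambda\beta_k-2\eps
\qquad(1\le k\le d).
\end{equation}
From now on $j,j'$ denote points of $\eta\Z$, while $i,u,u'$ denote points of
$u_1+\eta\Z$.

\medskip\noindent\emph{Step 3. Relaxing the incidence.}
We keep $L$ fixed and repeatedly replace $Z$ by a copy, which we again call
$Z$. This preserves \eqref{top}. We say that $Z$ is at \emph{stage $(i,k)$} if
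$$|X^l-x^l-tv^l|\lessapprox
\begin{cases}\delta^{i}&\text{for }l<k,\\ \delta^{i+\eta}&\text{for }l\ge k,
\end{cases}$$
and if, for all $u'$, $j'$, $l$ and $0\le\rho\le\eta$, the quantities
\begin{equation}\label{keep}
H(t_{u'+\rho}\mid L,t_{u'}),\qquad
H(v^l_{j'+\rho}\mid Z,v_{j'},v^{>l}_{j'+\eta})
\end{equation}
are at least as large as they were for the original $Z$. Stage $(i,d+1)$ is the
same as stage $(i-\eta,1)$.

Each replacement has the following form. Let $V$ be either trivial or equal to
$(v_j,v^{>k}_{j+\eta})$. Let $S$ be a variable which contains $t_u$ and $V$,
and which is determined both by $(L,t_u)$ and by $(Z,V)$. Let $Z'$ be a copy of
$Z$ over $S$, so that $t'_u=t_u$. Then
\begin{align*}
I(L;Z)+H(t_u\mid L)&=I(L,S;Z)=I(S;Z)+I(L;Z\mid S),\\
I(L;Z')+H(t_u\mid L)&=I(L,S;Z')=I(S;Z),
\end{align*}
and hence
\begin{equation}\label{drop}
I(L;Z')=I(L;Z)-I(L;Z\mid S).
\end{equation}

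We check that the quantities \eqref{keep} do not decrease. The first is
unchanged if $u'<u$. If $u'\ge u$, it becomes
$H(t_{u'+\rho}\mid S,t_{u'})$, which is at least its old value because
$(L,t_{u'})$ determines $S$. For the second, put
$V'=(v_{j'},v^{>l}_{j'+\eta})$. Either $(V',v^l_{j'+\eta})$ is a function of
$V$, or $V$ is a function of $V'$. In the former case the quantity involves
only $Z$ and $S$, and so is unchanged. In the latter case $(Z',V')$ determines
$S$, and the quantity becomes $H(v^l_{j'+\rho}\mid S,V')$. This is at least its
old value because $(Z,V')$ also determines $S$.

Suppose that $Z$ is at stage $(i,k)$. We give two ways to reach stage
$(i,k+1)$.

\smallskip\noindent\emph{First move} (for $k\le r$). Take $u=i$, take $V$
trivial, and let $S=(t_i,X_i,X^{>k}_{i+\eta})$. Since
$|v|\lessapprox\delta^\eta$, the pair $(L,t_i)$ determines both $S$ and
$X^k_{i+\eta}$, and $Z'$ is at stage $(i,k+1)$. By \eqref{drop} and
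\eqref{top}, the mutual information falls by at least
\begin{equation}\label{gain0}
g_k(i+\eta)-g_k(i).
\end{equation}

\smallskip\noindent\emph{Second move.} Let $j$ be active for $k$, and suppose
that $u=i-j\ge u_1-\eta$. Put $y=x+t_uv$, and take
$$V=(v_j,v^{>k}_{j+\eta}),\qquad S=(t_u,V,y_i,y^{>k}_{i+\eta}).$$
Since $|t-t_u|\lessapprox\delta^u$ and $u+j=i$, the pair $(Z,V)$ determines
$S$, and $Z'$ is at stage $(i,k+1)$. Now fix $S$ and put
\begin{gather*}
a=\delta^{-i}(y^k-y^k_i),\qquad b=\delta^{-j}(v^k-v^k_j),\\
\tau=\delta^{-u}(t-t_u),\qquad
\xi=\delta^{-i}\big(X^k-y^k_i-(t-t_u)v^k_j\big).
\end{gather*}
Then $|\xi-a-\tau b|\lessapprox\delta^\eta$. Let $\ell=(a,b)$ and
$p=(\tau,\xi)$, both taken at depth $\eta$. They are functions of $L$ and of
$Z$ respectively. By \eqref{keep} and \eqref{pencil}, for $0\le\rho\le\eta$,
$$H(\tau_\rho\mid\ell,S)\ge g(u+\rho)-g(u),\qquad
H(b_\rho\mid p,S)\ge\beta_{k,j}\rho-\eps'\eta .$$
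We apply Lemma \ref{local} with $\delta^\eta$ in place of $\delta$, after a
harmless affine normalization. By part (i) and \eqref{drop}, the mutual
information falls by at least
\begin{equation}\label{gain1}
g(u+\eta)-g(u)-\eps\eta .
\end{equation}
If $u=u_1-\eta$, we can use \eqref{first} and part (ii) instead. The fall is
then at least
\begin{equation}\label{gain2}
\big(\min(1,\beta_{k,j}+s_1)-\eps\big)\eta
\ \ge\ \big((1-s_1)\beta_{k,j}+s_1-\eps\big)\eta .
\end{equation}

\medskip\noindent\emph{Step 4. Summation.}
Let $j$ run downwards through the points of $\eta\Z\cap[0,\lambda-u_1]$, and
put $i=j+u_1-\eta$. For each $j$ let $k$ run from $1$ to $d$. The original $Z$
is at the first of these stages. At stage $(i,k)$ we make the second move, using
the largest $j^*\le j$ that is active for $k$. If there is no such $j^*$, we
make the first move when $k\le r$, and leave $Z$ unchanged when $k>r$.

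Fix $k$, and group the values of $j$ according to $j^*$. The value $j=j^*$
contributes \eqref{gain2}. The remaining values in its group use
$u=u_1,u_1+\eta,\dots$ in turn. Their contributions \eqref{gain1} telescope,
and by \eqref{clock} they amount to at least $(s_1-\eps)\eta$ each on average.
If $k\le r$, the values of $j$ that have no $j^*$ contribute a telescoping sum
of terms \eqref{gain0}. If these values fill an interval of length $j_0$, the
sum is at least $sj_0-O(\sqrt\theta)$.

By \eqref{active}, the total fall for the coordinate $k$ is thus at least
$$(1-s_1)\int_0^\lambda\beta_k+s_1\lambda\,\mathbf{1}_{k\le r}
-O(\sqrt\theta+\eps).$$
We sum over $k$ and let $\eps\to0$. Since the final mutual information is
nonnegative, the claim follows.
\end{proof}

\section{The plany reduction}\label{cell-sec}

We now start the proof of Proposition \ref{main}. We shall repeatedly restrict
a configuration to the lines in a smaller convex set.

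\begin{definition}
A \emph{cell} for a configuration consists of a line $(x_0,v_0)$ and a
positive definite matrix $A$, both depending only on $\delta$. We require that
$A$ has eigenvalues $\delta^{1-\lambda_k+o(1)}$ with $0\le\lambda_k\le1$, and
that the \emph{normalized line}
$$(\hat x,\hat v)=\big(A^{-1}(x-x_0),\ A^{-1}(v-v_0)\big)$$
has size $\lessapprox1$. We put $\Lambda=\sum_k\lambda_k$ and
$\lambda=\min_k\lambda_k$.
\end{definition}

After fixing a variable of zero entropy and recentering, we may assume that the
normalized line is bounded. In the same coordinates, $Z$ gives a point
$z=(t,\hat X)$ within $\delta^\lambda$ of the normalized line. Since the
directions are $\delta$-separated, we have $H(W)\le\Lambda$.

Let $\kappa$ be as in \eqref{star} in case (a). In case (b) we shall choose
$\kappa\in[s/2,1)$ in Section \ref{medium-sec}. To a configuration and a cell
we attach the number
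$$\Phi=H(W)-(2-s)m-sr\lambda+\kappa\big(\Lambda-H(W)\big).$$
The last term measures the room that is left in the cell. By Lemma \ref{two},
\begin{equation}\label{floor}
\Phi\ge-sr\lambda\ge-sr .
\end{equation}
For the configuration in Proposition \ref{main} and the cell with $A$ the
identity, we have $\Phi=d-(2-s)m-sr$. So we must show that $\Phi\ge0$.

Suppose for contradiction that $\Phi\le-\varphi$ for some $\varphi>0$. Fix
$\theta>0$, sufficiently small depending on $n$, $s$ and $\varphi$. We shall
show that \emph{whenever $\Phi\le-\varphi$, there is another configuration and
cell for which $\Phi$ is smaller by at least $c_0\theta$}, where $c_0>0$
depends only on $n,s,r,\kappa$. Finitely many repetitions then contradict
\eqref{floor}. Note that \eqref{floor} gives $\lambda\ge\varphi/sr$, which is
much larger than $\theta$.

The new configurations all come from the next lemma.

\begin{lemma}\label{step}
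Let $Y$ be independent of $Z$ given $W$, and let $0<\pi\le\lambda$. Suppose
that $Y$ specifies a $q$-dimensional subspace of $\R^d$, and specifies within
$\delta^\pi$ the projections of $\hat x$ and $\hat v$ onto it. Then after
fixing $Y$ we have a configuration and a cell for which $\Phi$ has changed by at
most
$$-(1-\kappa)I(Y;W)+(2-s)I(Y;W\mid Z)+sr\pi-\kappa q\pi .$$
\end{lemma}

\begin{proof}
Fixing $Y$ preserves \eqref{frost}. It lowers $H(W)$ by $I(Y;W)$ and lowers $m$
by $I(Y;W\mid Z)$. In normalized coordinates, contract the unit ball by
$\delta^\pi$ along the given subspace. The image of this ellipsoid under $A$
defines the new cell. It lowers $\Lambda$ by $q\pi$, and lowers $\lambda$ by at
most $\pi$.
\end{proof}

Next we show that a configuration with $\Phi\le-\varphi$ is plany.

\begin{lemma}\label{plany}
Suppose that $\Phi\le-\varphi$. Without changing $\Phi$, we may assume that
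there is a variable $G$, independent of $W$ given $Z$, whose values are affine
subspaces of $\R^d$ of dimension $r-1$, and such that $\hat v$ is within
$\delta^\theta$ of $G$.
\end{lemma}

\begin{proof}
Let $W^{(0)}=W$, and let $W^{(1)},\dots,W^{(r)}$ be successive copies of $W$
over $Z$. Suppose that some $\hat v^{(k)}$ is within $\delta^\theta$ of the
affine span of the earlier directions. Then we replace $W$ by $W^{(k)}$, and let
$G$ be a subspace of dimension $r-1$ containing this span, chosen as a function
of the earlier lines.

Otherwise the differences $\hat v^{(k)}-\hat v^{(0)}$ have wedge product
$\gtrapprox\delta^{r\theta}$. Let $L^{(k)}$ be the $k$-th normalized line at
depth $\lambda$, and let $L=L^{(0)}$. These lines obey the hypotheses of
Proposition \ref{broad}. By Lemma \ref{two} with $Y=L$, and then by Proposition
\ref{broad},
\begin{align*}
H(W)-(2-s)m&\ge H(L)-(2-s)H(L\mid Z)\\
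&=I(L;Z)-(1-s)H(\hat v_\lambda\mid Z)\ \ge\ sr\lambda-O(\sqrt\theta).
\end{align*}
Thus $\Phi\ge-O(\sqrt\theta)$, which is impossible for small $\theta$.
\end{proof}

Let $\Pi\subset\R^n$ be the affine span of the lines through $z$ with directions
in $G$. It has dimension $r$, and the normalized line lies within
$\delta^\theta$ of it. Let $P$ be the normalized line at depth $\theta$, and put
$$B=H(P\mid Z),\qquad D=H(P)-2B .$$
By Lemma \ref{plany}, we have $B=H(P\mid Z,G)\le(r-1)\theta$.

We call $D$ the \emph{defect}. It is the mutual information between two points
of a common $\delta^\theta$-tube. Indeed, let $(Z',\Pi')$ be a copy of
$(Z,\Pi)$ over $P$. By \eqref{sep}, the pair $(Z,Z')$ determines $P$, so
\eqref{markov} gives
\begin{equation}\label{defect}
I(Z',\Pi';Z)=I(Z';Z)=\big(H(P)-B\big)-B=D .
\end{equation}
Moreover the line $P$, and hence the point $z$, lies within $\delta^\theta$ of
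$\Pi'$.

If the defect is large, we can simply pass to a single $\delta^\theta$-tube.
Apply Lemma \ref{step} with $Y=P$, $\pi=\theta$ and $q=d$. Since
$2\kappa\ge s$, the change in $\Phi$ is at most
\begin{align}
&-(1-\kappa)D+(2\kappa-s)B+(sr-\kappa d)\theta\notag\\
&\qquad\le-(1-\kappa)D+\big(\kappa(2r-d)-2\kappa+s\big)\theta .\label{tube}
\end{align}
It remains to treat configurations of small defect.

\section{The plany case in high dimension}\label{high-sec}

Here we assume (a). If $D$ is small, then by \eqref{defect} the plane attached
to one point contains a substantial part of all the points. We use this to put
many lines into a common slab.

Let $\tilde\Pi$ be a copy of $\Pi'$ over $Z$, and put
$Y_0=(\tilde\Pi,t_\theta)$. By \eqref{markov} and \eqref{defect},
\begin{equation}\label{cheap}
I(Y_0;W)\le I(\tilde\Pi;W)+\theta\le I(\tilde\Pi;Z)+\theta\le D+\theta .
\end{equation}
The horizontal slices of $\tilde\Pi$ are translates of a subspace
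$U\subset\R^d$ of dimension $r-1$, and they move at bounded speed. Since $z$ is
within $\delta^\theta$ of $\tilde\Pi$, the variable $Y_0$ determines the
projection of $\hat x+t\hat v$ onto $U^\perp$ at depth $\theta$.

Let $N$ be the pair of projections of $\hat x$ and $\hat v$ onto $U^\perp$ at
depth $\theta$, and put $Y=(Y_0,N)$. Let $Z^*$ be a fresh copy of $Z$ over $W$.
We take $Z^*$ as the point of the configuration, which does not change $\Phi$.
Then $Y$ is independent of $Z^*$ given $W$. By \eqref{sep} we have
$|t-t^*|\gtrapprox1$, and so $(Y_0,Z^*)$ determines $N$. Therefore, by
\eqref{markov} and \eqref{cheap},
$$I(Y;W\mid Z^*)=I(Y_0;W\mid Z^*)\le I(Y_0;W)\le\min\big(I(Y;W),\ D+\theta\big).$$
Lemma \ref{step}, with $\pi=\theta$ and $q=d-r+1$, now changes $\Phi$ by at
most
\begin{equation}\label{slab}
(1-s+\kappa)(D+\theta)+sr\theta-\kappa(d-r+1)\theta .
\end{equation}

As functions of $D$, the bound \eqref{tube} is decreasing and the bound
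\eqref{slab} is increasing. Condition \eqref{star} says exactly that
\eqref{slab} is negative at the value of $D$ where \eqref{tube} vanishes. Both
bounds are linear in $(D,\theta)$, so one of them is always at most
$-c_0\theta$. This proves Proposition \ref{main} in case (a), and with it
Theorem \ref{high}.

\section{The plany case in medium dimension}\label{medium-sec}

Now let $r=d$, so that $\Pi$ is a hyperplane. In the previous section we paid
about $D$ to select a slab. A slab of codimension one is not worth this price.
We therefore look for a hyperplane that is canonically attached to the line,
and so obeys an approximate form of Lemma \ref{two}.

Informally, we attach to each point the smallest affine subspace $F$ through it
which is cheap to describe. Minimality forces $F$ to lie in every other cheap
subspace through the point. If $F$ contains the line, then it is the same for
all points of the line. If not, then the span of $F$ and the line is the same
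for all points of the line, and it can be recovered from any two of them.

\begin{lemma}\label{flat}
There is $C=C(n)\ge1$ with the following property. When $r=d$, there exist
$\pi\in[\theta/C,\theta]$ and a variable $Y$, determined by $W$, such that the
normalized line lies within $\delta^\pi$ of a hyperplane specified by $Y$, and
$$H(Y)\le CD,\qquad 2H(Y\mid Z)\le H(Y)+\frac{\pi D}{16d\theta}.$$
\end{lemma}

\begin{proof}
By a \emph{flat} we mean a variable whose values are affine subspaces of $\R^n$
of a fixed dimension. Distances between flats are measured inside a large fixed
ball. We write $F_u$ for the nearest element to $F$ in a maximal
$\delta^u$-separated set of subspaces of the same dimension. We shall use the
following elementary fact. Suppose that $z$ is within $\delta^p$ of both $F$ and
$F'$, but $F$ does not lie within $\delta^{p/2}$ of $F'$. Then $z$ is within
$\delta^{p/2}$ of a proper subspace of $F$ depending only on $F$ and $F'$. To
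see this, take an affine function of gradient one that vanishes on $F'$ and is
large somewhere on $F$, and consider its zero set in $F$.

\medskip\noindent\emph{The minimal flat.}
Put $N_0=1$, $K_l=10^5d\,4^lN_l$ and $N_{l+1}=K_lN_l$. Call a variable $Z_1$, in
any uniform family, a \emph{version} of $Z$ if its values are among those of $Z$
and $H(Z_1)=H(Z)$. Let $f_l$ be the least dimension of a flat $F$ such that, for
some version $Z_1$ and along some subsequence, the point $z_1$ is within
$\delta^{\theta/N_l}$ of $F$ and $I(F;Z_1)\le4^lD$.

By \eqref{defect} we have $f_0\le d$. The sequence $f_l$ is nonincreasing, so
$f_l=f_{l+1}$ for some $l\le d$. Fix this $l$ and write
$$f=f_l,\qquad p=\theta/N_l,\qquad c=4^lD,\qquad K=K_l .$$
Let $F^0$ be a flat realizing $f_l$. We restrict $Z$ to the range of the
corresponding version, which is a refinement, and sample $F^0$ from its
conditional law. Thus $F^0$ is attached to $Z$ itself.

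Let $F^1$ be a copy of $F^0$ over $Z$. Then $I(F^0,F^1;Z)\le2c$. As
$f_{l+1}=f$, the elementary fact shows that $F^0$ is within $\delta^{p/2}$ of
$F^1$. So $F:=F^0_{p/2}$ is determined by $F^1$, and is independent of $F^1$
given $Z$. It follows that $F$ is determined by $Z$, and that $H(F)\le c$. Also
$z$ is within $\delta^{p/2}$ of $F$.

The same reasoning gives the following rule, for $(Z,F)$ and for all its copies.
\begin{quote}
$(*)$ Let $2p/K\le p'\le p/2$. If $F'$ is a flat with $I(F';Z)\le3c$, and $z$ is
within $\delta^{p'}$ of $F'$, then $F$ lies within $\delta^{p'/2}$ of $F'$.
\end{quote}
Indeed $I(F,F';Z)\le H(F)+I(F';Z)\le4c$, so a failure of $(*)$ would give
$f_{l+1}<f$.

Let $\delta^{\gamma+o(1)}$ be the greatest distance from a point of the line $P$
to $F$. Let $(Z_1,F_1)$ and $(Z_2,F_2)$ be successive copies of $(Z,F)$ over
$P$.

\medskip\noindent\emph{Case 1: $\gamma\ge2p/K$.}
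The point $z_1$ is within $\delta^{2p/K}$ of $F$. By $(*)$, the flats $F_1$ and
$F$ are within $\delta^{p/K}$ of each other. Put $\pi=p/K$ and $Y=F_\pi$. Then
$Y$ is determined by $F_1$ and is independent of $F_1$ given $P$, so $Y$ is
determined by $P$. We have $H(Y)\le c$ and $H(Y\mid Z)=0$. As $f\le d$, the flat
$Y$ lies in a hyperplane, and we are done.

\medskip\noindent\emph{Case 2: $\gamma<2p/K$.}
By \eqref{defect} and $(*)$, the flat $F$ lies within $\delta^{p/4}$ of $\Pi'$.
If $f=d$, the line $P$ would then lie within $\delta^{p/4}$ of $F$, which is not
the case. Hence $f\le d-1$.

Let $\Psi$ be the span of $F$ and a point of $P$ farthest from $F$. This is a
proper flat of dimension $f+1$. Since $P$ passes within $\delta^{p/2}$ of $F$ at
time $t$, the whole line lies within $\delta^{p/2}$ of $\Psi$. By \eqref{sep},
the points $z_1$ and $z_2$ are at distance $\delta^{\gamma+o(1)}$ from $F$. So
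each of $(F,Z_1)$ and $(F,Z_2)$ determines $\Psi_{p/3}$. By \eqref{defect},
$$H(\Psi_{p/3})\le H(F)+I(Z_1;Z_2\mid F)\le2H(F)+D\le3c .$$
By $(*)$, the flat $F_1$ lies within $\delta^{p/6}$ of $\Psi$. The flat $\Psi_1$
built from $F_1$ and $P$ is therefore within $\delta^{p/6-\gamma}$ of $\Psi$. As
in Case 1, it follows that $\Psi_{p/7}$ is determined by $P$.

Put $\zeta=4p/K$. The interval $[p/14,p/7]$ contains $\lfloor K/56\rfloor$
disjoint intervals of length $\zeta$. So we can choose $\pi\in[p/14,p/7]$ with
\begin{equation}\label{flatpig}
H(\Psi_\pi)-H(\Psi_{\pi-\zeta})\le\frac{200c}{K}\le\frac{\pi D}{16d\theta}.
\end{equation}
We put $Y=\Psi_\pi$. Then $Y$ is determined by $P$, we have $H(Y)\le3c$, and the
line lies within $\delta^\pi$ of $Y$.

It remains to bound $H(Y\mid Z)$. Let $(Z'',F'',P'')$ be a copy of $(Z,F,P)$
over $Y$. We claim that $z''$ is not within $\delta^\zeta$ of $F$. Suppose that
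it is. Then $(*)$ shows that $F''$ and $F$ are within $\delta^{2p/K}$ of each
other. Since $Y$ is determined by $P''$, we have
$$H(t''_u\mid P'',Y,F)=H(t_u\mid P)\ge su .$$
Copying $Z''$ over $(P'',Y,F)$ and using \eqref{sep}, we obtain two points of
$P''$ at distance $\gtrapprox1$ from each other, both within $\delta^\zeta$ of
$F$. Hence all of $P''$ is within $\delta^\zeta$ of $F$, and so within
$\delta^{2p/K}$ of $F''$. This contradicts $\gamma<2p/K$, and proves the claim.

Both $F$ and $z''$ lie within $\delta^\pi$ of $Y$. By the claim, their span is
within $\delta^{\pi-\zeta}$ of $\Psi$. Thus $(Z,Z'')$ determines
$\Psi_{\pi-\zeta}$. From \eqref{flatpig} and \eqref{markov} we conclude that
$$H(Y\mid Z)\le I(Z'';Y\mid Z)+\frac{\pi D}{16d\theta}
\le H(Y)-H(Y\mid Z)+\frac{\pi D}{16d\theta}.$$
The lemma follows, with $C=14N_{d+1}$.
\end{proof}

We can now finish the proof of Proposition \ref{main} in case (b). With $C$ as
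in Lemma \ref{flat}, put
$$\kappa=\frac{1}{16dC^2},\qquad s_0(n)=\frac{\kappa}{4d}.$$
If $D\ge4\kappa d\theta$, then the change \eqref{tube} is at most
$-D/2+\kappa d\theta\le-\kappa d\theta$.

Suppose instead that $D<4\kappa d\theta$. Then Lemma \ref{flat} gives $Y$ and
$\pi$ with
$$H(Y)\le\frac{\pi}{4},\qquad 2H(Y\mid Z)\le H(Y)+\frac{\kappa\pi}{4}.$$
The normalized line has bounded slope and lies within $\delta^\pi$ of a
hyperplane specified by $Y$. So the unit normal of this hyperplane has a
component in $\R^d$ of size $\gtrsim1$, and $Y$ specifies within $\delta^\pi$
the projections of $\hat x$ and $\hat v$ onto that component. By Lemma
\ref{step} with $q=1$, the change in $\Phi$ is at most
$$\kappa H(Y)+\frac{\kappa\pi}{4}+sd\pi-\kappa\pi
\le-\frac{\kappa\pi}{4}\le-\frac{\kappa\theta}{4C}.$$
In either case $\Phi$ falls by a fixed multiple of $\theta$. This proves
Proposition \ref{main} in case (b), and with it Theorem \ref{medium}.

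We close by locating the gap between Theorem \ref{medium} and \eqref{conj}. It
comes from \eqref{gain2}, which is wasteful unless $\beta_{k,j}$ is close to $0$
or $1$. If the gain there were $\beta_{k,j}+s_1$, then the factor $1-s$ in
Proposition \ref{broad} would become $1$, and the case $r=d$ would correspond
exactly to \eqref{conj}. We have not been able to exclude that about half of the
coordinates have $\beta_{k,j}=1$ and the rest have $\beta_{k,j}=0$.

\end{document}
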